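\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lmm}[equation]{Lemma}
\newtheorem{varthm}{Theorem}
\renewcommand{\thevarthm}{\Alph{varthm}}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{exmp}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\DeclareMathOperator{\orb}{orb}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Co}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Gb}{\overline G}

\title{Secondary Euler classes and degrees of orbit closures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a representation of a connected complex reductive group $G$. We give a closed formula, in terms of roots and weights alone, for the equivariant class of the closure of a general orbit in $V$. The class turns out to be the integral of an Euler class over a compactification of $G$. We also give a formula for every orbit with finite stabiliser, in terms of one convex cone and a resolution of certain ideals on the flag variety.

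As an application we find the degree of the linear orbit of a general hypersurface of any degree and dimension. For a general quartic surface it is $270351360$.
\end{abstract}
\maketitle

\section*{Introduction}

Let $G$ be a connected complex reductive group and $V$ a finite-dimensional representation of $G$. The \emph{orbit class} of $v\in V$ is
$$\orb(v)=|G_v|\cdot[\overline{Gv}]\in A^*_G(V)$$
if the stabiliser $G_v$ is finite, and $0$ otherwise. It counts how often $v$ occurs, up to isomorphism, in a family. When $G$ contains the scalars, it also determines the degree of the orbit closure in $\PP(V)$. In this paper we calculate $\orb(v)$ for all $G$ and $V$.

The model for our results is a theorem of P.~Aluffi and C.~Faber \cite{AF93}. For a general plane curve of degree $d\ge3$, the degree of the closure of the $PGL_3$-orbit, multiplied by the order of the stabiliser, is
\begin{equation}\label{AF}\tag{$*$}
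d^8-1372d^4+7992d^3-15879d^2+10638d.
\end{equation}
The question goes back to F.~Enriques and G.~Fano, who treated general binary forms in 1897. Aluffi and Faber later found the degrees for all plane curves \cite{AF00}. Orbit classes are known for point configurations \cite{BF17,LPST20}, for plane cubics and many plane quartics \cite{LPT}, and for representations of $GL_2$ \cite{De24}. Kazarnovskii's formula \cite{Ka87} gives the degree of the image of $G$ in a space of endomorphisms. For a general cubic surface the degree $96120$ was found numerically in \cite{BTW20}. It was proved by A.~Deopurkar, A.~Patel and D.~Tseng \cite{DPT}, who determined the orbit class using test families special to cubic surfaces. Following Aluffi and Faber, they point to the case of an arbitrary group and representation as an open problem \cite[\S1.5]{DPT}. To our knowledge, even the degree for a general quartic surface was unknown.

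Our construction resembles one of A.~Gorinov and N.~Konovalov \cite{GK}. They extract invariants of an orbit map from an equivariant Euler class. To do so they glue a bundle to itself along the action map and the projection, and take the Euler class of the result; this gives their \emph{secondary} Euler class. We work on a compactification $\Gb$ of the group. The two sides of the action are then joined by a vector bundle $\mathcal Q$ on $\Gb$, and we show that the integral of $e(\mathcal Q)$ is the class of a general orbit.

\smallskip

To state the results, fix a Borel subgroup $B=TU$. Let $W$ be the Weyl group and $C$ the cone of dominant real cocharacters of $T$. We view characters as linear forms on $\mathfrak t$, so that $A_G^*(V)=\mathbb Q[\mathfrak t]^W$. For a rational function $f$ on $\mathfrak t$ put
$$\partial f=\sum_{w\in W}w\Bigl(f\Big/\prod_{\beta>0}\beta\Bigr),$$
where $\beta$ runs through the positive roots. We use two variables $a,b\in\mathfrak t$ and write $\partial_a,\partial_b$ accordingly.

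A rational polyhedral cone $\sigma$ has an \emph{equivariant multiplicity} $m_\sigma$. This rational function is additive under subdivision, and it vanishes if $\sigma$ contains a line or has empty interior. For a simplicial cone $\{\chi_1,\dots,\chi_r\ge0\}$ it equals $|\det(\chi_1,\dots,\chi_r)|/(\chi_1\cdots\chi_r)$.

The kernels of the non-zero weights of $V$ cut $C$ into cones $\sigma$ of full dimension. Let $S(\sigma)$ be the multiset of weights that are negative in the interior of $\sigma$.

\begin{varthm}\label{A}
For general $v\in V$ we have
$$\orb(v)=\partial_a\partial_b\Bigl(\sum_\sigma m_\sigma(a+b)\prod_{\mu\notin S(\sigma)}\mu(a)\prod_{\mu\in S(\sigma)}\bigl(-\mu(b)\bigr)\Bigr)\Big|_{b=0},$$
where $\mu$ runs through the weights of $V$ with multiplicities. Only the cones with $|S(\sigma)|\le\dim G/B$ contribute.
\end{varthm}

A sufficient condition for $v$ to be general in this sense is given in Definition~\ref{regular}.

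Now let $v$ be arbitrary, and set $F=B\backslash G$. Write $\mu\le\nu$ if $\nu-\mu$ is a sum of positive roots. For a weight $\nu$ of $V$, let $I_\nu\subset\mathcal O_F$ be the ideal generated by the components of $gv$ of weights $\mu\le\nu$. Choose a proper birational map $\widetilde F\to F$ with $\widetilde F$ smooth, and a simple normal crossing divisor $E_1+\dots+E_k$ on $\widetilde F$, such that each non-zero $I_\nu$ pulls back to $\mathcal O(-\sum_j c_{\nu j}E_j)$. Define
$$\Gamma=\Bigl\{(\alpha,e)\in C\times\mathbb R_{\ge0}^k\Bigm|\nu(\alpha)+\sum_jc_{\nu j}e_j\ge0\text{ whenever }I_\nu\neq0\Bigr\},\qquad M(x,e)=e_1\cdots e_k\,m_\Gamma(x,e).$$

\begin{varthm}\label{B}
If $0$ is a weight of $V$, then $\orb(v)=0$ for all $v$. Otherwise, for every $v\in V$,
$$\orb(v)=\prod_\mu\mu(a)\cdot\partial_a\int_{\widetilde F}M(a+b,E_1,\dots,E_k).$$
Here $\chi(b)$ denotes the divisor class on $F$ attached to a character $\chi$, with the sign for which dominant characters give nef classes.
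\end{varthm}

Unlike Theorem~\ref{A}, this formula requires a resolution, but only on the flag variety. For $GL_2$ no blow-up is needed, and $\Gamma$ plays the role of the Newton polygons of \cite{De24}.

Finally, let $P_n(d)$ be the degree of the closure of the $PGL_n$-orbit of a general hypersurface of degree $d$ in $\PP^{n-1}$, multiplied by the order of the stabiliser. We set $P_n(d)=0$ if the stabiliser is infinite. Theorem~\ref{A} gives $P_n(d)$ for all $n$ and $d$.

\begin{varthm}\label{C}
\begin{enumerate}
\item For fixed $n\ge2$ and $d\ge2n-3$, the difference $d^{n^2-1}-P_n(d)$ is a polynomial in $d$ of degree at most $2n-2$ without constant term.
\item For $d\ge4$, the orbit closure of a general surface of degree $d$ in $\PP^3$ has degree
\begin{multline*}
d^{15}-23378355\,d^6+301204820\,d^5-1561932330\,d^4\\
+4057402884\,d^3-5256602880\,d^2+2701788480\,d.
\end{multline*}
For quartics this is $270351360$.
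\end{enumerate}
\end{varthm}

Several tools in the proofs are borrowed. The bundle $\mathcal Q$ is a version, for a group, of MacPherson's graph construction \cite[\S18.1]{Fu98}. Closures of groups in Grassmannians of linear relations were studied by Yu.~Neretin \cite{Ne98}. Localisation was applied to orbit classes in \cite{BF17,LPT,De24}, and the use of a single cone in Theorem~\ref{B} is modelled on Aluffi's formula for monomial Segre classes \cite{Al16}.

\smallskip

In Section~\ref{s1} we construct $\mathcal Q$ and prove Theorem~\ref{A}. Theorem~\ref{B} is proved in Section~\ref{s2}. In Section~\ref{s3} we specialise to hypersurfaces, prove Theorem~\ref{C}, and recover \eqref{AF} and the number $96120$. Appendix~\ref{app} lists the coefficients needed for surfaces.

{\bf Notation.} Chow groups have rational coefficients, and $e(-)$ is the equivariant Euler class. The unipotent radical of the Borel subgroup opposite to $B$ is $U^-$. For a cocharacter $\alpha$ we write $V_{\alpha\ge0}$ for the sum of the weight spaces with $\mu(\alpha)\ge0$, and similarly for other signs.

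\section{Secondary Euler classes and general orbits}\label{s1}

In Section~\ref{s11} we recall the compactifications of $G$ that we use and extend the graph of the action to them. In Section~\ref{s12} we identify the resulting Euler class with the orbit class.

\subsection{The graph bundle}\label{s11}

Let $\Sigma$ be a smooth fan contained in $C$, and let $Z\supset T$ be its toric variety. We need the following standard facts on toroidal embeddings; see \cite[\S6.2]{BK05} and \cite[\S3.1]{Br98}.

\begin{prop}\label{toroidal}
There is a smooth $G\times G$-variety $G_\Sigma$ that contains $G$ as a dense open orbit and $Z$ as a locally closed subvariety, and has the following properties.
\begin{enumerate}
\item The map $U\times Z\times U^-\to G_\Sigma$, $(u,z,u^-)\mapsto uzu^-$, is an open embedding. The translates of its image cover $G_\Sigma$.
\item If $\tau\in\Sigma$ has full dimension and $z_\tau\in Z$ is the corresponding fixed point, then $Gz_\tau G\cong G/B^-\times B\backslash G$. The $T\times T$-fixed points are the points $wz_\tau w'$ with $w,w'\in W$.
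\item If the support of $\Sigma$ is $C$, then $G_\Sigma$ is complete.
\end{enumerate}
\end{prop}

Choose $\Sigma$ with support $C$ so that it refines the cones $\sigma$, and put $\Gb=G_\Sigma$. Let $(g_1,g_2)\in G\times G$ act on $G$ by $g\mapsto g_1gg_2^{-1}$, and on $V\oplus V$ by $g_2\oplus g_1$. The map that sends $g$ to its graph $\mathcal S_g=\{(y,gy)\mid y\in V\}$ is then equivariant.

\begin{lmm}\label{graph}
This map extends to a morphism from $\Gb$ to the Grassmannian of $V\oplus V$. Let $z\in Z$ lie in the $T$-orbit of a cone $\tau$, and let $\alpha$ be in the relative interior of $\tau$. Then
$$\mathcal S_z=(V_{\alpha>0}\oplus0)+(0\oplus V_{\alpha<0})+(\text{the graph of an automorphism of }V_{\alpha=0}).$$
\end{lmm}

\begin{proof}
For $t\in T$, the space $\mathcal S_t$ is the sum of the graphs of the scalars $\mu(t)$ on the weight spaces. No weight changes sign on a cone of $\Sigma$, so each $\mu$ extends to a morphism $Z\to\PP^1$. This gives the extension to $Z$ and the stated formula. By equivariance the map extends to the charts of Proposition~\ref{toroidal}(1). The extensions agree because $G$ is dense.
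\end{proof}

\begin{dfn}
The \emph{graph bundle} is the $G\times G$-equivariant bundle $\mathcal Q=(V\oplus V)/\mathcal S$ on $\Gb$. It has rank $\dim V$.
\end{dfn}

\begin{exmp}
Let $G=\Co^*$ act with positive weights, and write $e(V)=f(a)$. Then $\Gb=\PP^1$. The fibre of $\mathcal Q$ is $V$ with the left action at $0$, and $V$ with the right action at $\infty$. Hence $\int_{\Gb}e(\mathcal Q)=(f(a)-f(b))/(a-b)$. This divided difference is the analogue, in our setting, of the secondary class of \cite[\S1]{GK}.
\end{exmp}

\subsection{Calculating the orbit class}\label{s12}

For $\alpha\in C$ the subspace $V_{\alpha\ge0}$ is $B$-stable.

\begin{dfn}\label{regular}
A vector $v$ is \emph{flag-regular} if, for every $\alpha\in C$, the locus $\{Bg\in F\mid gv\in V_{\alpha\ge0}\}$ is empty or has codimension $\dim V_{\alpha<0}$.
\end{dfn}

This locus is the zero set of a section of a bundle of rank $\dim V_{\alpha<0}$, and the sections coming from $V$ generate that bundle. Only finitely many subspaces $V_{\alpha\ge0}$ occur. So a general $v$ is flag-regular. The condition is also $G$-invariant.

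\begin{prop}\label{main}
If $v$ is flag-regular, then $\orb(v)=\int_{\Gb}e(\mathcal Q)$, where the Euler class is equivariant for the left action of $G$.
\end{prop}

\begin{proof}
Consider the section $(x,y)\mapsto(v,y)\bmod\mathcal S_x$ of $\mathcal Q$ on $\Gb\times V$. It is equivariant for the left action. Over $G$ its zero scheme $Y_v$ is the reduced graph of the orbit map $g\mapsto gv$. Every component of $Y_v$ has dimension at least $\dim G$.

We claim that the part of $Y_v$ over $\Gb\setminus G$ has smaller dimension. A left translation preserves $Y_v$, and a right translation replaces $v$ by another flag-regular vector. So it suffices to work in the chart $U\times Z\times U^-$. Let $z$ lie in the $T$-orbit of a cone $\tau\ne0$, and take $\alpha$ as in Lemma~\ref{graph}. The point $(uzu^-,y)$ belongs to $Y_v$ if and only if $(u^-v,u^{-1}y)\in\mathcal S_z$. This forces $u^-v\in V_{\alpha\ge0}$, which cuts out a subset of $U^-$ that is empty or of codimension $\dim V_{\alpha<0}$. When it holds, $y$ varies in an affine space of dimension $\dim V_{\alpha<0}$. Thus this stratum has dimension at most $\dim G-\dim\tau$, which proves the claim.

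It follows that $e(\mathcal Q)$ is the class of the closure of the graph of the orbit map. Its push-forward along the proper map $\Gb\times V\to V$ is $\orb(v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
We calculate $\int_{\Gb}e(\mathcal Q)$ equivariantly for $T\times T$ by localisation \cite{EG98}. Let $a$ and $b$ be the parameters of the left and right actions.

Let $\tau=\{\chi_1,\dots,\chi_r\ge0\}$ be a maximal cone of $\Sigma$, where the $\chi_i$ form a basis of the character lattice, and let $\sigma\supset\tau$. By Proposition~\ref{toroidal}(1), the tangent weights at $z_\tau$ are $\beta(a)$ and $-\beta(b)$ for $\beta>0$, together with the $\chi_i(a-b)$. By Lemma~\ref{graph}, the weights of $\mathcal Q$ at $z_\tau$ are $\mu(b)$ for $\mu\in S(\sigma)$ and $\mu(a)$ for the other weights.

Now sum over the fixed points $wz_\tau w'$, use $\sum_{\tau\subset\sigma}m_\tau=m_\sigma$, and replace $b$ by $-b$. We get the expression in the theorem before the substitution $b=0$; in particular, that expression is a polynomial. Setting $b=0$ forgets the right action, so Proposition~\ref{main} gives the formula.

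For general $a$, each summand is regular at $b=0$. The operator $\partial_b$ followed by evaluation at $b=0$ is then integration over $F$. This proves the last assertion.
\end{proof}

\section{Arbitrary orbits}\label{s2}

For special $v$ the scheme $Y_v$ may have extra components, so we work with the closure $Y\subset\Gb\times V$ of the graph of the orbit map. We localise with respect to the left action only. Near the fixed locus, $Y$ is then birational to an affine space bundle over a family of toric varieties.

\subsection{Equivariant volumes}

Let $N$ be a $T$-variety with complete fixed locus. By the localisation theorem \cite{EG98}, after inverting the non-zero characters the class $[N]$ is the push-forward of a unique class on $N^T$. Let $\vol(N)$ be the integral of this class. The following properties are immediate.
\begin{itemize}
\item The volume is unchanged by proper birational equivariant maps.
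\item It is a sum of contributions of the components of $N^T$. Each contribution can be calculated in an invariant open neighbourhood of that component.
\item If $N$ is smooth, then $\vol(N)$ is the integral over $N^T$ of the inverse Euler class of the normal bundle.
\end{itemize}

Suppose first that $V^T\neq0$. The orbit of a $T$-fixed vector is closed, and $\overline{Gv}$ contains only one closed orbit. So some point of $V^T$ lies outside $\overline{Gv}$. Restricting to this point gives $\orb(v)=0$.

From now on assume $V^T=0$. Then $Y^T\subset\Gb{}^T\times\{0\}$ is complete, and pushing forward to $V$ gives
\begin{equation}\label{orbvol}
\orb(v)=\prod_\mu\mu(a)\cdot\vol(Y).
\end{equation}

\subsection{Reduction to a toric family}

Let $P=U\backslash G$, which is a $T$-torsor over $F$. Let $\mathcal Z=Z\times^TP$ be the associated bundle with fibre $Z$; it contains $P$ as a dense open subset. For $g\in G$ put $\Gb_g=UZU^-g$, and let $\mathcal Z_g\cong Z\times U^-$ be the part of $\mathcal Z$ over the cell $B\backslash BU^-g$. Set $\Gb{}^\circ=\bigcup_g\Gb_g$.

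\begin{lmm}\label{torsor}
The map $G\to P$ extends to a morphism $\Gb{}^\circ\to\mathcal Z$. The preimage of $\mathcal Z_g$ is $\Gb_g\cong U\times\mathcal Z_g$.
\end{lmm}

\begin{proof}
The projections $\Gb_g\to\mathcal Z_g$ agree on $G$, so they glue. Suppose $x=uzu^-g$ maps into $\mathcal Z_1$. Then $u^-g=u'tu_1^-$ with $u'\in U$, $t\in T$ and $u_1^-\in U^-$. The positive roots are regular functions on $Z$, so the conjugation map $T\times U\to U$ extends to $Z\times U$. Hence $zu'=u''z$ for some $u''\in U$, and $x=uu''(zt)u_1^-\in\Gb_1$. The general case follows by right translation.
\end{proof}

The charts show that the fixed locus of the left $T$-action on $\Gb{}^\circ$ is $\bigsqcup_\tau z_\tau G$, with $\tau$ maximal. Every component of $\Gb{}^T$ is complete and stable under the right action, so it contains a $T\times T$-fixed point. Hence $\Gb{}^T=\bigsqcup_{w,\tau}wz_\tau G$. Since $Y$ is $G$-stable, we obtain
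\begin{equation}\label{weyl}
\vol(Y)=\sum_{w\in W}w\bigl(\vol(Y^\circ)\bigr),\qquad Y^\circ=Y\cap(\Gb{}^\circ\times V).
\end{equation}

We now construct a smooth model of $Y^\circ$. Choose a smooth fan with support $\Gamma$, each cone of which projects into a cone of $\Sigma$. Let $\mathcal T$ be its toric variety, with torus $T\times(\Co^*)^k$ and coordinates $(t,s)$. It maps to $Z$ and to $\A^k$. Whenever $I_\nu\ne0$, the monomial $f_\nu=\nu(t)\prod_js_j^{c_{\nu j}}$ is regular on $\mathcal T$.

Let $\widetilde P\to\widetilde F$ be the fibre product of the pull-back of $P$ with the frame bundles of the $\mathcal O(E_j)$. The equations of the $E_j$ define an equivariant map $\widetilde P\to\A^k$. It is smooth because the divisor has simple normal crossings. Put
$$\mathcal Y=(\mathcal T\times_{\A^k}\widetilde P)\big/\bigl(T\times(\Co^*)^k\bigr).$$
This is a smooth variety with a left $T$-action and a map to $\mathcal Z$. The part of $P$ over $\widetilde F\setminus\bigcup E_j$ is a dense open subset of it. Locally over $\widetilde F$ we have $\mathcal Y=\mathcal T\times_{\A^k}\widetilde F$, with the $s_j$ identified with local equations of the $E_j$.

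\begin{lmm}\label{model}
The variety $Y'=\Gb{}^\circ\times_{\mathcal Z}\mathcal Y$ admits a proper birational $T$-equivariant map to $Y^\circ$.
\end{lmm}

\begin{proof}
We work over $\Gb_g$ and locally on $\widetilde F$. The orbit map is $(u,t,u^-)\mapsto u\cdot tu^-gv$. The coordinates of $tu^-gv$ have the form $\mu(t)\varphi$, where $\varphi$ is a coordinate of the component of $u^-gv$ of weight $\mu$. Such a $\varphi$ lies in $I_\mu$, so $\mu(t)\varphi$ is a multiple of $f_\mu$ by a regular function on $\widetilde F$. Thus the orbit map is regular on $Y'$.

Conversely, $(\nu-\mu)(t)$ is regular on $Z$ when $\mu\le\nu$. So each $f_\nu$ is a linear combination of the coordinates of $tu^-gv$, with coefficients regular on $Z\times\widetilde F$.

By the definition of $\Gamma$ and the toric criterion for properness, the $f_\nu$ define a proper map from $\mathcal T$ to $Z\times\A^k\times\prod_\nu\A^1$. After base change, the map $\mathcal Y\to Z\times\widetilde F\times\prod_\nu\A^1$ is proper. By the previous paragraph it factors through $Z\times\widetilde F\times V$. So $\mathcal Y\to Z\times\widetilde F\times V$ is proper as well. Hence $Y'\to\Gb{}^\circ\times V$ is proper, and it is birational onto its image $Y^\circ$.
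\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By Lemma~\ref{torsor}, the map $Y'\to\mathcal Y$ is locally a product with $U$, on which $T$ acts by conjugation. It therefore identifies the fixed loci. Its relative tangent bundle is trivial, with weights $\beta(a)$ for $\beta>0$. So Lemma~\ref{model} and \eqref{weyl} give
$$\vol(Y)=\partial_a\vol(\mathcal Y).$$

Let $\mathbf A$ be the vector space with one coordinate for each simple root and one for each $f_\nu$. The map $\mathcal T\to\mathbf A\times\A^k$ given by these monomials and the $s_j$ is proper, again by the definition of $\Gamma$. By localisation for the torus of $\mathcal T$, the push-forward of $[\mathcal T]$ is $e(\mathbf A)\,M(x,e)$. In particular, this product is a polynomial in $x$ and $e$.

Now base change along the smooth map $\widetilde P\to\A^k$ and pass to the quotient. We get a proper map from $\mathcal Y$ to the total space of the vector bundle $\mathcal W$ on $\widetilde F$ associated with $\mathbf A$. The push-forward of $[\mathcal Y]$ is the same polynomial, evaluated at $x=a+b$ and $e_j=E_j$. The left $T$-weights on $\mathcal W$ are the simple roots and the weights $\nu$, and all of these are non-zero. So we may divide by $e(\mathcal W)$, which gives
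$$\vol(\mathcal Y)=\int_{\widetilde F}M(a+b,E_1,\dots,E_k).$$
The theorem now follows from \eqref{orbvol}.
\end{proof}

\section{Examples}\label{s3}

Here we apply Theorem~\ref{A} to hypersurfaces. Section~\ref{s31} gives a general procedure and proves the first part of Theorem~\ref{C}. We then carry the procedure out for curves and surfaces.

\subsection{Generalities}\label{s31}

Let $G=GL_n$, $V=\mathrm{Sym}^d\Co^n$ and $C=\{\alpha_1\le\dots\le\alpha_n\}$. The weights are
$$\mu_u(x)=dx_1+\sum_{j\ge2}u_j(x_j-x_1),\qquad u=(u_2,\dots,u_n)\in\mathbb Z_{\ge0}^{n-1},\quad|u|\le d.$$
We label each cone $\sigma$ by $S=S(\sigma)$, regarded as a set of indices $u$. A scalar matrix acts through its $d$-th power. So $P_n(d)$ is $d^{n^2-1}$ times the value of $\orb(v)/e(V)$ at $a=(1,\dots,1)$.

\begin{lmm}\label{matrix}
For $GL_m$ and $x=a+b$ we have
$$\partial_a\partial_b\,\frac1{x_1(x_2-x_1)\cdots(x_m-x_{m-1})}=\prod_{i,j}\frac1{a_i+b_j}.$$
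\end{lmm}

\begin{proof}
The toroidal embedding given by the cone $\{0\le\alpha_1\le\dots\le\alpha_m\}$ is the iterated blow-up of the space of matrices along the rank loci. After replacing $b$ by $-b$, the two sides are the $T\times T$-volumes of these two varieties.
\end{proof}

So the cone with $S=\varnothing$ contributes $d^{n^2-1}$ to $P_n(d)$. For the other cones put
$$t=da_1,\qquad z_j=a_1-a_j,\qquad h=-b_1,\qquad\zeta_j=b_1-b_j.$$
On $F$, the class $h$ is the hyperplane class of $\PP^{n-1}$, and the $\zeta_j$ are the Chern roots of its cotangent bundle. Write
$$A_u=\mu_u(a)=t-u\cdot z,\qquad L_u=-\mu_u(b)=dh+u\cdot\zeta,\qquad D_u=\mu_u(a+b)=A_u-L_u.$$
Let $m'_S=m_\sigma/d$. This is the multiplicity with respect to the lattice spanned by $\mu_0$ and the roots. Define
$$\Phi=\partial_z\int_F\sum_{S\ne\varnothing}m'_S(a+b)\prod_{u\in S}\frac{L_u}{A_u},$$
where $\partial_z$ is antisymmetrisation in $z_2,\dots,z_n$ followed by division by $\prod_{i<j}(z_i-z_j)$.

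\begin{rmk}\label{vanish}
A term vanishes whenever $\prod_{u\in S}L_u=0$ on $F$. This happens if $S$ contains $(0,\dots,0,1)$. The product is then divisible by the Euler class of the first jet bundle of $\mathcal O(d)$, whose vanishing is the basis of \cite{GK}. It also happens if $S$ contains an index with $|u|\ge2n-3$. In that case $S$ contains $(j,0,\dots,0)$ for $0\le j\le2n-3$. These $2n-2$ factors come from the variety of point--line flags, which has dimension $2n-3$.
\end{rmk}

\begin{prop}\label{degree}
Let $d\ge2n-3$. Then $\Phi|_{t=1}$ is regular at $z=0$. If $\sum_\lambda\phi_\lambda s_\lambda(z)$ is its expansion in Schur polynomials, then
$$P_n(d)=d^{n^2-1}+\sum_{|\lambda|\le n-1}(-1)^{|\lambda|}\binom{n^2-1}{n-1-|\lambda|}s_\lambda(1^n)\,d^{\,n-1-|\lambda|}\phi_\lambda.$$
Each $\phi_\lambda$ is a polynomial in $d$ of degree at most $n-1$ without constant term.
\end{prop}

\begin{proof}
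By Remark~\ref{vanish} we may keep only those $S$ in which all indices have $|u|\le2n-4$. Their cones are cut out by roots and by weights with $|u|\le2n-3$. In the coordinates $\mu_0$, $x_j-x_1$ these cones do not depend on $d$. None of them has a facet in the wall $\alpha_1=\alpha_2$, because $S$ would then contain $(d,0,\dots,0)$.

The function $m'_S$ has at most simple poles, and they lie along the normals to the facets. A weight does not vanish at $t=1$, $z=0$, $b=0$, so only the facets in walls of $C$ need attention. Suppose a facet lies in the wall of a simple root $\beta$, with reflection $s$. Then $S$ is $s$-stable. So the summand and its image under $(a,b)\mapsto(sa,sb)$ have opposite residues along $\beta(a+b)=0$.

These two terms occur with the same sign when we antisymmetrise in $a_2,\dots,a_n$ and in $b_2,\dots,b_n$. Hence the poles along roots cancel. The result is divisible by both Vandermonde determinants, which proves regularity.

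What remains of $\int_F$ is an integral over $\PP^{n-1}$. At $t=1$ the integrand depends on $d$ only through $dh$, and it is divisible by $L_0=dh$. This proves the assertion about $\phi_\lambda$.

Similarly, what remains of $\partial_a$, evaluated at $a=(1,\dots,1)$, is an integral over a second $\PP^{n-1}$, with hyperplane class $\kappa$. There $t=d(1-\kappa)$, and the $z_j$ are the Chern roots of the cotangent bundle. So $s_\lambda(z)=(-\kappa)^{|\lambda|}s_\lambda(1^n)$. The function $\Phi$ is homogeneous of degree $-(n^2-n+1)$ in $(t,z)$. Therefore $\phi_\lambda$ enters $P_n(d)$ with the factor
$$d^{n^2}\int_{\PP^{n-1}}\frac{(-\kappa)^{|\lambda|}s_\lambda(1^n)}{\bigl(d(1-\kappa)\bigr)^{n^2-n+1+|\lambda|}},$$
which is the factor in the statement.
\end{proof}

This proves part 1 of Theorem~\ref{C}.

\subsection{Plane curves}

Let $n=3$ and $d\ge3$. The non-empty sets that contribute are $\{00\}$, $\{00,10\}$ and $\{00,10,20\}$. They correspond to points, tangent lines and flexes. Their multiplicities $m'_S$ are
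$$\frac{-1}{D_{00}D_{10}(x_3-x_2)},\qquad\frac{-1}{D_{10}D_{20}D_{01}},\qquad\frac{-1}{D_{20}D_{30}D_{01}}.$$
Together with Theorem~\ref{A}, this gives the orbit class of a general plane curve of every degree $d\ge3$. The three contributions to $P_3(d)$ are $-d$ times
$$140d^3-456d^2+507d-189,\qquad644d^3-3480d^2+6237d-3699,\qquad588d^3-4056d^2+9135d-6750.$$
Adding them to $d^8$ gives \eqref{AF}.

\subsection{Surfaces}\label{s33}

Let $n=4$ and $t=1$, and assume for now that $d\ge5$. Abbreviate the index $(i,j,0)$ to $ij$. Put $p=(\alpha_2-\alpha_1)/(-d\alpha_1)$ and $q=(\alpha_3-\alpha_1)/(-d\alpha_1)$. Then $0\le p\le q$, and $ij\in S$ if and only if $ip+jq<1$.

By Remark~\ref{vanish} we discard the sets that contain $(0,0,1)$ or $50$, and those with more than six elements. We also discard the sets that contain $02$: they contribute six factors from the five-dimensional variety of point--plane flags. The following cones remain, where $k=2,\dots,5$.
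$$\begin{array}{c|l|l}
&\text{region}&S\\\hline
(0)&p>1&00\\
(k)&\frac1k<p<\frac1{k-1},\quad q>1&00,\dots,(k-1)0\\
(k')&\frac1k<p<\frac1{k-1},\quad\max(p,1-p)<q<1&00,\dots,(k-1)0,\ 01\\
(6)&\frac13<p,\quad\frac12<q<1-p&00,10,20,01,11\\
(7)&\frac14<p<\frac13,\quad\frac12<q<1-p&00,10,20,30,01,11
\end{array}$$
There is one further facet, involving $\alpha_4$. It is $\alpha_4\ge\alpha_3$ when $q>1$, and $\mu_{(0,0,1)}\ge0$ when $q<1$.

By Lemma~\ref{matrix} with $m=3$, the cone $(0)$ contributes $-d\Psi_0$ to $\Phi$, where $\Psi_0$ is the coefficient of $h^2$ in
$$\frac1{1-dh}\prod_{j=2}^4\frac{1-z_j-dh}{(1-z_j-(d-1)h)^4}.$$

Let $X$ be a smooth surface of degree $d$. The projectivised tangent bundle $\PP(T_X)$ has class $L_{00}L_{10}$ in the variety of point--line flags, and class $L_{00}L_{10}L_{01}$ in $F$. On it we have $\zeta_3=(d-4)h-\zeta_2$ and $\zeta_4=-dh$, so that $D_{(0,0,1)}=1-z_4$. Write $\langle\,\cdot\,\rangle$ for $\frac1d\int_{\PP(T_X)}$. Then
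$$\langle h^3\rangle=0,\qquad\langle h^2\zeta_2\rangle=1,\qquad\langle h\zeta_2^2\rangle=d-4,\qquad\langle\zeta_2^3\rangle=10-4d.$$

For the cone $(k)$, Lemma~\ref{matrix} with $m=2$ produces the factor $\prod_{j=3,4}(1-z_j)^{-1}(1-z_j-L_{01})^{-1}$. This is the divided difference in $z_3,z_4$ of $1/(A_{01}D_{01}(1-z_4))$. For $k\ge3$, the cone $(k')$ is the difference of the parts $q>1-p$ and $q>1$ of the $k$-th strip. So
$$m'_{(k')}=\frac{-1}{D_{(k-1)0}D_{k0}(1-z_4)}\Bigl(\frac1{D_{11}}-\frac1{D_{01}}\Bigr),$$
and the second term cancels the contribution of $(k)$.

For $k=2$ the same holds with $D_{11}$ replaced by the root $\delta=D_{01}-D_{10}$. We remove this pole using the identity
$$\frac1{D_{10}D_{20}\delta}=\frac1{D_{10}D_{20}D_{11}}+\frac1{D_{10}D_{11}(D_{10}+D_{01})}+\frac2{\delta D_{11}(D_{10}+D_{01})}.$$
Antisymmetrising in $a_2,a_3$ and in $b_2,b_3$ kills the last term, since it kills $1/\delta$ and the other factors are symmetric.

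Altogether,
\begin{equation}\label{Phi}
\Phi=-d\Bigl(\Psi_0+\partial_z\frac{\Psi_1+\dots+\Psi_7}{1-z_4}\Bigr),
\end{equation}
where
\begin{align*}
\Psi_1&=\Bigl\langle\frac1{D_{10}D_{11}(D_{10}+D_{01})\,A_{10}A_{01}}\Bigr\rangle,\\
\Psi_k&=\Bigl\langle\frac{\prod_{j=2}^{k-1}L_{j0}}{D_{(k-1)0}D_{k0}D_{11}\,A_{01}\prod_{j=1}^{k-1}A_{j0}}\Bigr\rangle\qquad(2\le k\le5),\\
\Psi_6&=\Bigl\langle\frac{L_{20}L_{11}}{D_{30}D_{11}D_{02}\,A_{10}A_{20}A_{01}A_{11}}\Bigr\rangle,\\
\Psi_7&=\Bigl\langle\frac{L_{20}L_{30}L_{11}}{D_{30}D_{40}\,A_{10}A_{20}A_{30}A_{01}A_{11}}\Bigl(\frac2{D_{02}}-\frac1{D_{11}}\Bigr)\Bigr\rangle.
\end{align*}

\begin{proof}[Proof of part 2 of Theorem~\ref{C}]
Let $\psi_\lambda$ be the Schur coefficients of the expression in parentheses in \eqref{Phi}. Put
$$U_0=\psi_\varnothing,\qquad U_1=\psi_1,\qquad U_2=5\psi_2+3\psi_{11},\qquad U_3=5\psi_3+5\psi_{21}+\psi_{111}.$$
Proposition~\ref{degree} then reads
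$$P_4(d)=d^{15}-d\,(455d^3U_0-420d^2U_1+30dU_2-4U_3).$$
Summing the contributions listed in Appendix~\ref{app} gives
\begin{align*}
U_0&=51381d^2-244024d+268176,\\
U_1&=452795d^2-2191560d+2434896,\\
U_2&=17315235d^2-85213768d+95556720,\\
U_3&=119583381d^2-597475320d+675447120.
\end{align*}
Substituting these yields the stated polynomial for $d\ge5$.

For $d=4$, only the cones with $40\in S$ change. They contribute zero, and so does $\Psi_5$, because $\langle L_{20}L_{30}L_{40}\rangle=5(d-4)(7d-12)$ vanishes. So the formula holds for $d=4$ as well. Finally, a general surface of degree $d\ge3$ has no non-trivial projective automorphisms \cite{MM63}. Hence $P_4(d)$ is the degree of the orbit closure.
\end{proof}

\begin{rmk}
Cubic surfaces provide a check. For $d=3$ the terms $\Psi_0,\dots,\Psi_3$ and $\Psi_6$ are unchanged, and together they contribute $-15019344$. The cones with $30\in S$ are different, which reflects the $27$ lines. They are given by $S=\{00,10,20,30\}$, $S\cup\{01\}$ and $S\cup\{01,11\}$, and they contribute $-954693$, $1932174$ and $-210924$. The total is
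$$3^{15}-15019344-954693+1932174-210924=96120,$$
in agreement with \cite{BTW20,DPT}.
\end{rmk}

\appendix
\section{Tables}\label{app}

Let $f=\sum f_{ij}z_2^iz_3^j$, and put $\hat f_{ij}=f_{ij}-f_{ji}$. If $\lambda+(2,1,0)=(i,j,l)$, then the coefficient of $s_\lambda$ in $\partial_z(f/(1-z_4))$ is $\hat f_{ij}-\hat f_{il}+\hat f_{jl}$. So only the Taylor expansions of $\Psi_1,\dots,\Psi_7$ up to order $6$ are needed. For example,
$$\Psi_5=5(d-4)(7d-12)\,\frac{1+19z_2+216z_2^2+1914z_2^3+14607z_2^4+100953z_2^5+\cdots}{(1-z_2-z_3)(1-z_3)}.$$
The tables give the contribution of each $\Psi_i$ to $U_0,\dots,U_3$. A triple $(r,s,t)$ stands for $rd^2+sd+t$.

$$\begin{array}{c|l|l}
&U_0&U_1\\\hline
\Psi_0&(55,-132,78)&(198,-480,286)\\
\Psi_1&(295,-932,734)&(1454,-4640,3694)\\
\Psi_2&(5282,-20440,19156)&(33420,-130048,122484)\\
\Psi_3&(13748,-62868,67044)&(109426,-502428,537076)\\
\Psi_4&(15160,-77812,89148)&(143808,-741356,850956)\\
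\Psi_5&215\cdot(35,-200,240)&2343\cdot(35,-200,240)\\
\Psi_6&(3948,-16392,16992)&(32280,-134064,139008)\\
\Psi_7&244\cdot(22,-92,96)&2282\cdot(22,-92,96)
\end{array}$$

$$\begin{array}{c|l|l}
&U_2&U_3\\\hline
\Psi_0&(3042,-7436,4462)&(8281,-20384,12306)\\
\Psi_1&(30940,-99776,80328)&(117936,-384384,312956)\\
\Psi_2&(900930,-3522868,3332810)&(4303607,-16899808,16052082)\\
\Psi_3&(3687626,-16995124,18207828)&(21948549,-101518968,108998944)\\
\Psi_4&(5775762,-29893348,34371660)&(41045731,-213237312,245583072)\\
\Psi_5&108153\cdot(35,-200,240)&885203\cdot(35,-200,240)\\
\Psi_6&(1126500,-4679736,4853472)&(6964908,-28940760,30021888)\\
\Psi_7&91140\cdot(22,-92,96)&646012\cdot(22,-92,96)
\end{array}$$

\end{document}
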